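# Initial forms, approximation and boundedness of Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Birkar's theorem that varieties of fixed dimension admitting an $\epsilon$-log canonical weak log Fano structure form a bounded family (the Borisov–Alexeev–Borisov conjecture). It does not rely on boundedness of complements, on Birkar's effective birationality and volume theorems, or on the toric case. The main step is a lower bound for log canonical thresholds, proved using Kawamata–Viehweg vanishing and Dirichlet's approximation theorem.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Singularities of small divisors. 4. Birational anti-pluricanonical systems of bounded volume. 5. Proof of the main results.

## 1. Introduction

The ground field is $\mathbb C$, except in Theorem 1.1, where it is any algebraically closed field of characteristic zero.

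**Boundedness of Fano varieties.** Boundedness was proved for smooth Fano varieties in [KMM], for $\epsilon$-lc Fano surfaces in [A], and for $\epsilon$-lc toric Fano varieties in [BB]. The general statement, conjectured by Alexeev and by A. and L. Borisov, is a theorem of Birkar [B21, Theorem 1.1]. Our purpose is to give a simpler proof of it.

**Theorem 1.1.** *Fix $d\in\mathbb N$ and a real number $\epsilon>0$. Consider the projective varieties $X$ of dimension $d$ which carry an $\mathbb R$-boundary $B$ such that*

- *$(X,B)$ is $\epsilon$-lc, and*
- *$-(K_X+B)$ is nef and big.*

*These varieties form a bounded family.*

Birkar's proof, surveyed in [Ke], occupies two papers. The first [B19] establishes boundedness of complements, effective birationality, an inductive volume bound, and a boundedness criterion in terms of lc thresholds. The second [B21] bounds the thresholds, using a further theorem on complements and a reduction to the toric case. Recently Jiao [J] obtained explicit threshold estimates over projective space by successive projections. Bie, Du and Yu [BDY] developed these into sharp estimates for Fano varieties, using Theorem 1.1 as an input. We know of no complete proof of Theorem 1.1 other than Birkar's.

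The proof below uses no result of [B19] or [B21]. Besides textbook material and [BCHM], it uses three theorems, stated in Section 2. One is adjunction to an lc centre. The other two are boundedness theorems of Hacon, McKernan and Xu and of Hacon and Xu, on which Birkar's proof also rests. These two apply only once a klt boundary with controlled coefficients has been found, and finding one is the problem solved here.

**Singularities of small divisors.** Our main tool is a variant of Birkar's lower bound for lc thresholds of divisors of bounded degree. It allows negative coefficients, so that it can be applied on members of covering families.

**Theorem 1.2.** *Given $d,r\in\mathbb N$ and $\epsilon>0$, there is a rational number $\delta>0$ with the following property. Assume*

- *$\phi\colon Y\to X$ is a birational morphism of normal projective varieties of dimension $d$, with $Y$ smooth,*
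- *$M$ is the pullback to $Y$ of an ample $\mathbb Q$-divisor on $X$, and $M^d\le r$,*
- *$H$ is a base point free and big divisor on $Y$, and $M-H$ is pseudo-effective,*
- *$(Y,\Gamma)$ is sub-$\epsilon$-lc, and $H-(K_Y+\Gamma)$ is nef,*
- *$D\ge0$, $\delta M-D$ is pseudo-effective, and $\phi_*(\Gamma+D)\ge0$.*

*Then $(Y,\Gamma+D)$ is sub-klt.*

**Anti-pluricanonical systems.** From Theorem 1.2 we deduce the next statement by induction on dimension. Theorem 1.1 then follows from [HX], as it does in [B21].

**Theorem 1.3.** *Given $d\in\mathbb N$ and $\epsilon>0$, there is $n\in\mathbb N$ with the following property. For every $\epsilon$-lc Fano variety $X$ of dimension $d$ there is a natural number $j\le n$ such that $|-jK_X|$ defines a birational map and has a member $D$ with $(X,\frac1jD)$ klt.*

**Sketch of the proof of Theorem 1.2.** If the conclusion fails, we find a sub-lc pair $(Y,\Theta)$ with an lc place $E$. The initial forms along $E$ of the sections of $nH$ span a space of dimension at least $n^d/d!$. Vanishing on the deformation to the normal cone of $E$ shows that this dimension grows at most like $n^{d-1}$ while their transcendence degree stays constant and less than $d$. So $\operatorname{ord}_E$ is monomial in $d$ functions of bounded degree. We approximate the direction of its weight vector by a bounded integral vector. This gives a divisor of very small log discrepancy along which $D$ has small order, contradicting the sub-$\epsilon$-lc assumption.

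**Sketch of the proof of Theorem 1.3.** Let $M$ be the first multiple of $-K_X$ whose Seshadri constant at a very general point exceeds $2d$. If $M^d$ is very large, then $X$ is covered by subvarieties of bounded degree which are lc centres of very small divisors. Theorem 1.2 and adjunction show that they are pairwise disjoint. They are therefore $\epsilon$-lc Fano varieties, and induction gives a contradiction with the connectedness theorem. Once $M^d$ is bounded, Theorem 1.2 applies to $X$ itself and produces the divisor $D$.

**Sources of the ideas.** Making a divisor toroidal over a bounded model is the central idea of [B21], and also of Xu's theorem on quasi-monomial valuations [X]. Both use complements, which our Lemma 3.2 replaces. Lifting sections from several fibres at once goes back to Kollár [Ko]. Diophantine approximation is classical in the toric problem [He]. Lipschitz dependence on monomial weights is studied in [BFJ], and valuations of roots are used to estimate discrepancies in [J] and [BDY].

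Section 4 uses the differentiation method of [EKL], in the form developed in [N], [HK] and [AI]. Comparing adjunction with the crepant pullback on a covering family comes from [HMX14, Section 4] and [B19, Section 3].

## 2. Preliminaries

**2.1. Conventions.** Divisors have rational coefficients unless we say otherwise. We write $D=D^+-D^-$ for the decomposition into positive and negative parts, and $D\preceq D'$ if $D'-D$ is pseudo-effective. *Free* means Cartier and base point free. For an integral divisor $D$ we regard $H^0(D)$ as a space of rational functions. *Vanishing* refers to the Kawamata–Viehweg theorem.

A *sub-pair* $(X,B)$ is a normal variety with a divisor, of arbitrary coefficients, such that $K_X+B$ is $\mathbb Q$-Cartier. It is a *pair* if $B\ge0$. The log discrepancy of a prime divisor $E$ over $X$ is $a(E,X,B)$. The sub-pair is sub-$\epsilon$-lc, sub-klt or sub-lc if all log discrepancies are $\ge\epsilon$, $>0$ or $\ge0$, respectively. For pairs we drop "sub". We always take $\epsilon\le1$. A *Fano variety* is a projective klt variety with $-K_X$ ample.

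The non-klt locus is denoted by $\operatorname{Nklt}(X,B)$. For a projective pair with $-(K_X+B)$ ample it is connected [K+, Theorem 17.4].

**2.2. Linear systems.** We use two elementary facts.

(1) If a Cartier divisor $D$ on a normal projective variety of dimension $d$ defines a generically finite map, then $h^0(D)\le\operatorname{vol}(D)+d$. Indeed, the degree of the image exceeds its codimension and is at most $\operatorname{vol}(D)$.

(2) Let $Y$ be smooth and projective, and let $N$ be nef and big, with fractional part of simple normal crossing (snc) support. Let $H$ be free, defining a morphism with image of dimension $>j$. The intersection $T$ of $j$ general members of $|H|$ is smooth and irreducible, and
$$H^0(Y,K_Y+\lceil N\rceil+jH)\longrightarrow H^0(T,K_T+\lceil N|_T\rceil)$$
is surjective. This follows by cutting with one member at a time and applying vanishing.

**2.3. Adjunction.** Let $(X,\Delta)$ be a projective pair. Let $G$ be a positive-dimensional irreducible component of $\operatorname{Nklt}(X,\Delta)$ at whose generic point the pair is lc.

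Let $P$ be a prime divisor on a resolution of $G$, and let $T$ be an lc place with centre $G$. Realise $T$ on a log resolution of $(X,\Delta)$ so that it maps to that resolution of $G$ by a morphism $h$, and write $K_T+\Delta_T=(K_X+\Delta)|_T$ by divisorial adjunction. Take the largest $\lambda\in\mathbb R$ such that $(T,\Delta_T+\lambda h^*P)$ is sub-lc over the generic point of $P$. We denote the infimum of these numbers, over all $T$, by $\alpha_{X,\Delta}(P)$.

The following is a precise form of Kawamata's subadjunction [Ka].

**Theorem 2.4** ([FH, Theorem 1.2 and Definition 1.3]). *On every sufficiently high resolution $G'$ of $G$ we can write $(K_X+\Delta)|_{G'}\equiv K_{G'}+B'+J$, with $\mathbb Q$-divisors $B'$ and $J$, so that $J$ is nef and*

1. *$a(P,G',B')=\alpha_{X,\Delta}(P)$ for every prime divisor $P$ over $G$;*
2. *the pushdown of $B'$ to the normalisation of $G$ is effective;*
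3. *if $(G',B')$ is sub-klt, then $G$ is a connected component of $\operatorname{Nklt}(X,\Delta)$.*

**2.5. Boundedness of pairs with controlled coefficients.** The next two results are used only in Section 5.

**Theorem 2.6** ([HMX13, Theorem 3.1] and [HMX14, Theorem 1.6]). *Fix $d,q\in\mathbb N$ and $v,\epsilon>0$. Consider the projective $\epsilon$-lc pairs $(X,\Delta)$ of dimension $d$ such that*

- *$q\Delta$ is integral and $K_X+\Delta$ is ample,*
- *$\operatorname{vol}(q(K_X+\Delta))\le v$, and*
- *$|K_X+q(K_X+\Delta)|$ defines a birational map.*

*These pairs are log bounded. In particular, each $X$ has a very ample divisor $A$ with $A^{d-1}\cdot\Delta$ bounded in terms of $d,q,v,\epsilon$.*

The first reference gives log birational boundedness, and the second upgrades it to log boundedness.

**Theorem 2.7** ([HX, Theorem 1.3]). *Fix $d,q\in\mathbb N$. The projective klt pairs $(X,\Omega)$ of dimension $d$ with $q\Omega$ integral, $K_X+\Omega\sim_{\mathbb Q}0$ and $\Omega$ big form a bounded family.*

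## 3. Singularities of small divisors

In this section we prove Theorem 1.2. Neither the minimal model program nor induction on dimension is needed.

**3.1. Setting.** Until the end of Proposition 3.3 we assume that

- $Y$ is smooth and projective of dimension $d$, and $H$ is free and big,
- $\Theta$ has snc support and coefficients $\le1$, and $E$ is a component with coefficient $1$,
- $H-(K_Y+\Theta)$ is ample, and
- $\operatorname{vol}(H+Q)\le r$, where $Q=\lceil\Theta^-\rceil$.

We take $H$ general in its linear system, and put $U_m=H^0(mH)$ and $U'_m=H^0(mH+Q)$ for $m\ge1$. The space $U_1$ contains $1$ and $d$ algebraically independent functions. Together with 2.2(1) this gives
$$\binom{m+d}{d}\le\dim U_m\le\dim U_m'\le rm^d+d.\tag{3.1.1}$$

For a small rational $\gamma>0$, let $\Theta_\gamma$ be obtained from $\Theta$ by lowering every coefficient $1$ to $1-\gamma$. Then $H-(K_Y+\Theta_\gamma)$ is ample and $\lceil-\Theta_\gamma\rceil=Q$.

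Put $v=\operatorname{ord}_E$ and fix an equation $z$ of $E$ at its generic point. The *initial form* of a non-zero $f\in\mathbb C(Y)$ is
$$\operatorname{in}(f)=(fz^{-v(f)})|_E\cdot\tau^{v(f)}\in\mathbb C(E)(\tau),$$
where $\tau$ is a variable. For a finite-dimensional space $U\subset\mathbb C(Y)$, let $\operatorname{in}(U)$ be the span of the initial forms of its non-zero elements. This is the graded space of $U$ with respect to $v$, so $\dim\operatorname{in}(U)=\dim U$.

**Lemma 3.2.** *There is $m\in\mathbb N$, depending only on $d$ and $r$, such that $U_m$ contains functions $f_1,\dots,f_d$ whose initial forms are algebraically independent over $\mathbb C$.*

*Proof.* Let $e(k)$ be the transcendence degree of the field generated by $\operatorname{in}(U_k)$. It is non-decreasing in $k$, and $e(1)\ge1$. Suppose that $k<n$ and $e(k)=e(n)=e<d$. We will bound $n$ in terms of $d,r,k$. Applying this at most $d-1$ times gives a bounded $m$ with $e(m)=d$, which proves the lemma.

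*Step 1.* We first realise initial forms as restrictions to a divisor. Let $t$ be the coordinate on $\mathbb A^1$, and let $\mathcal Y$ be the blowup of $Y\times\mathbb A^1$ along $E\times\{0\}$. Denote the exceptional divisor by $P_0$ and the projection to $Y$ by $\sigma$. Then $\mathbb C(P_0)=\mathbb C(E)(\tau)$ with $\tau=z/t$, and
$$\operatorname{ord}_{P_0}\Big(\sum g_it^i\Big)=\min_i\,(v(g_i)+i),\qquad (ft^{-v(f)})|_{P_0}=\operatorname{in}(f).\tag{3.2.1}$$

Let $\Psi_0$ be the birational transform of $(1-\gamma)(Y\times\{0\})+\Theta_\gamma\times\mathbb A^1$. Then $P_0+\Psi_0$ has snc support, and the coefficients of $\Psi_0$ are $<1$. Moreover
$$\sigma^*H-(K_{\mathcal Y}+P_0+\Psi_0)\sim_{\mathbb Q}\sigma^*(H-K_Y-\Theta_\gamma)-2\gamma P_0,$$
which is ample over $\mathbb A^1$ for small $\gamma$.

For $i=k,n$, the functions $ft^{-v(f)}$ with $0\ne f\in U_i$ generate a fractional ideal on $\mathcal Y$. It contains $1$ and equals $\mathcal O(i\sigma^*H)$ where $t\ne0$. Take a log resolution $W\to\mathcal Y$ of these two ideals and of the divisors above, which is an isomorphism where $t\ne0$. The ideals become $\mathcal O_W(R_k)$ and $\mathcal O_W(R_n)$, with $R_k$ and $R_n$ effective and free.

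Let $P$ be the birational transform of $P_0$. By (3.2.1), $P$ is not a component of $R_i$, and $\mathcal O_P(R_i|_P)$ is generated by $\operatorname{in}(U_i)$. Let $K_W+P+\Psi$ and $H_W$ be the pullbacks of $K_{\mathcal Y}+P_0+\Psi_0$ and $H$. Since $P_0$ is the only component of $P_0+\Psi_0$ with coefficient $1$, the coefficients of $\Psi$ are $<1$.

*Step 2.* Next we bound from above the number of sections of an adjoint divisor on $P$. Put
$$N_0=H_W-(K_W+P+\Psi),\qquad N=N_0+\tfrac1nR_n,$$
$$D=K_W+P+\lceil N\rceil+(e-1)R_k=H_W+\lceil\tfrac1nR_n-\Psi\rceil+(e-1)R_k.$$
The divisor $N_0$ is nef and big over $\mathbb A^1$, and $N_0|_P$ is nef and big. The last expression for $D$ shows that $D\ge0$ and that $P$ is not a component of $D$. It also shows that, where $t\ne0$, $D$ is the pullback of $(2+(e-1)k)H+Q$. Note that $2+(e-1)k\le dk$.

Thus every section of $D$ lies in $U'_{dk}[t,t^{-1}]$, and by (3.2.1) its restriction to $P$ lies in $\operatorname{in}(U'_{dk})$. Vanishing over $\mathbb A^1$ gives $H^1(W,D-P)=0$, so every section of $D|_P$ is such a restriction. Hence
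$$h^0(D|_P)\le b:=r(dk)^d+d.$$
This bound does not involve $n$.

*Step 3.* Now we bound the same number from below. The spaces $\operatorname{in}(U_k)$ and $\operatorname{in}(U_n)$ define two morphisms on $P$. Let $P\to Z$ be the Stein factorisation of their product. Since $e(k)=e(n)=e$, we have $\dim Z=e$, and $R_k|_P$ and $R_n|_P$ are linearly equivalent to the pullbacks of free and big divisors $A_k$ and $A_n$ on $Z$.

Let $C\subset Z$ be the curve cut out by $e-1$ general members of $|A_k|$, and let $T\subset P$ be its inverse image. Put $s=\lfloor A_n\cdot C/n\rfloor$, and let $F_1,\dots,F_s$ be general fibres of $T\to C$. Then $N|_T-\sum F_i$ is the sum of $N_0|_T$ and a nef divisor, so it is nef and big. Since $D|_T\sim K_T+\lceil N|_T\rceil$, 2.2(2) and vanishing give surjections
$$H^0(D|_P)\longrightarrow H^0(D|_T)\longrightarrow\bigoplus_{i=1}^sH^0(D|_{F_i}).$$
Every summand is non-zero, because $D|_P$ is effective and the $F_i$ are general. Therefore $s\le b$, and so $A_n\cdot A_k^{e-1}\le(b+1)n$.

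*Step 4.* Finally we compare growth rates. As $A_k^e\ge1$, the Khovanskii–Teissier inequality [L, Theorem 1.6.1] gives $A_n^e\le(A_n\cdot A_k^{e-1})^e$. By (3.1.1) and 2.2(1),
$$\binom{n+d}{d}\le\dim\operatorname{in}(U_n)\le h^0(A_n)\le A_n^e+e\le\big((b+1)n\big)^{d-1}+d.$$
This bounds $n$ in terms of $d$ and $b$. ∎

**Proposition 3.3.** *Given $d,r\in\mathbb N$ and $\eta>0$, there is $c>0$ with the following property. In the setting of 3.1 there is a prime divisor $S$ over $Y$ such that*

- *$a(S,Y,\Theta)<\eta$, and*
- *$\operatorname{ord}_SD\le c$ for every $0\le D\sim_{\mathbb Q}H$.*

*Proof. Step 1.* We begin with monomial valuations. Take $m$ and $f=(f_1,\dots,f_d)$ from Lemma 3.2. The $f_i$ are algebraically independent, and $[\mathbb C(Y):\mathbb C(f)]\le\nu:=m^dr$. For $w\in\mathbb Q^d$, let $|w|$ be the maximum norm, and let $v_w$ be the monomial valuation of $\mathbb C(f)$ with $v_w(f_i)=w_i$.

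Since the initial forms are independent, $\operatorname{ord}_E$ extends $v_{w_0}$, where $w_0=(v(f_1),\dots,v(f_d))$. We have $w_0\ne0$, because $\mathbb C(Y)$ is algebraic over $\mathbb C(f)$.

Put
$$\omega=\frac{df_1}{f_1}\wedge\dots\wedge\frac{df_d}{f_d},\qquad\Lambda=-\operatorname{div}\omega\sim-K_Y.$$
For $0\ne p\in\mathbb Z^d$, the valuation $v_p$ is a positive integral multiple of the order along a toric divisor. It has finitely many extensions to $\mathbb C(Y)$. Each has the form $\lambda^{-1}\operatorname{ord}_S$, where $S$ is a prime divisor over $Y$ and $0<\lambda\le\nu$. The form $\omega$ has a simple pole along every toric divisor, and simple poles are preserved by finite extensions. So for every such $S$, including $E$,
$$a(S,Y,\Lambda)=0.\tag{3.3.1}$$

*Step 2.* We prove a Lipschitz estimate. For $0\ne g\in\mathbb C(Y)$ put $\deg g=(mH)^{d-1}\cdot(\operatorname{div}g)^+$. We claim that for $w,w'\in\mathbb Q^d$ and any extension $u$ of $v_w$ to $\mathbb C(Y)$, there is an extension $u'$ of $v_{w'}$ with
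$$|u(g)-u'(g)|\le2\,|w-w'|\deg g.\tag{3.3.2}$$

We may assume that $g$ is not constant. Let $\Phi(x,y)=\sum\varphi_j(x_1,\dots,x_d)y^j$ be the irreducible polynomial with $\Phi(f,g)=0$. For general $y_0\in\mathbb C$, the polynomial $\Phi(x,y_0)$ is reduced of degree $\max_j\deg\varphi_j$. It defines the closure of the image of $\{g=y_0\}$ under $f$. Intersect this hypersurface with a general line. Its points lift to isolated points of the intersection of $\{g=y_0\}$ with $d-1$ members of the free system $|mH|$. Hence $\deg\varphi_j\le\deg g$ for all $j$.

The values $u(g)$, as $u$ runs over the extensions of $v_w$, are the negatives of the slopes of the Newton polygon of the points $(j,v_w(\varphi_j))$. Replacing $w$ by $w'$ moves each point, and hence the polygon, vertically by at most $|w-w'|\deg g$. The slope over each interval $[j,j+1]$ changes by at most twice this amount. This proves the claim.

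*Step 3.* We bound the degrees of $\Lambda^+$ and $\Theta^-$. The poles of $\omega$ are simple and lie among the zeros and poles of the $f_i$. So $H^{d-1}\cdot\Lambda^+\le(dm+1)r$.

Let $C$ be the curve cut out by $d-1$ general members of $|H|$. Apply 2.2(2) to the ample divisor $N=H-K_Y-\Theta_\gamma$. It shows that $U'_d$ surjects onto the sections of
$$(dH+Q)|_C\sim K_C+\lceil N|_C\rceil.$$
This divisor has degree greater than $\deg K_C$, so by Riemann–Roch its $h^0$ is at least half its degree. Hence
$$H^{d-1}\cdot\Theta^-\le Q\cdot C\le2(rd^d+d).$$
We can therefore fix $c_1$, depending only on $d$ and $r$, with
$$(mH)^{d-1}\cdot(\Lambda^++H+\Theta^-)\le c_1.$$

*Step 4.* We approximate $w_0$ and obtain $S$. Fix an integer $h\ge2$ with $2\nu c_1/h<\eta$. By Dirichlet's theorem there are an integer $1\le q\le h^d$ and $p\in\mathbb Z^d$ such that
$$\Big|\frac{q}{|w_0|}w_0-p\Big|\le\frac1h.$$
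Then $|p|=q$, so $p\ne0$.

Choose $H'\in|H|$ and $0\le A\sim_{\mathbb Q}H-K_Y-\Theta$ whose supports contain neither $E$ nor the centre of any extension of $v_p$. There are $l\in\mathbb N$ and a rational function $g$ with
$$\Lambda+H'-\Theta-A=\tfrac1l\operatorname{div}g.$$
By Step 3, $\deg g\le lc_1$. If $S$ is $E$ or corresponds to an extension of $v_p$, then (3.3.1) gives
$$a(S,Y,\Theta)=\operatorname{ord}_S(\Lambda-\Theta)=\tfrac1l\operatorname{ord}_S(g).$$
In particular $\operatorname{ord}_E(g)=0$.

Apply (3.3.2) to $u=\frac{q}{|w_0|}\operatorname{ord}_E$ and $w'=p$. We get an extension $u'=\lambda^{-1}\operatorname{ord}_S$ of $v_p$ with $|u'(g)|\le2lc_1/h$. For this divisor,
$$a(S,Y,\Theta)\le2\nu c_1/h<\eta.$$

Now let $0\le D\sim_{\mathbb Q}H$, and write $D-H'=\frac1{l'}\operatorname{div}g'$. Then $\deg g'\le l'm^{d-1}r$. The only extension of $v_0$ is the trivial valuation, so (3.3.2) with $w=p$ and $w'=0$ gives $|u'(g')|\le2|p|\deg g'$. Thus
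$$\operatorname{ord}_SD=\frac{\lambda}{l'}u'(g')\le c:=2\nu h^dm^{d-1}r.$$
∎

*Proof of Theorem 1.2.* Let $c$ be given by Proposition 3.3 for the data $d$, $(d+5)^dr$ and $\epsilon/2$. Choose a rational $\delta'\in(0,1]$ with $\delta'c\le\epsilon$, and put $\delta=\delta'/(dr+1)$. Suppose that $(Y,\Gamma+D)$ is not sub-klt.

*Step 1.* We make some reductions. We have $H^d\ge1$ and $H^{d-1}\cdot M\le r$, so $(dr+1)H-M$ is big by [L, Theorem 2.2.15]. Hence $\delta'H-D$ is big. A general choice of $d+1$ sections of $H$ defines a generically finite morphism $Y\to\mathbb P^d$. Let $R\sim K_Y+(d+1)H$ be its ramification divisor, which is effective and integral.

Enlarge $D$ so that $\delta'H-D$ is ample. Pass to a log resolution, replacing $\Gamma$ by its crepant pullback, $R$ by the new ramification divisor, and $D,H,M$ by their pullbacks. Add a small effective exceptional divisor to $D$ to restore ampleness. Now $\delta'H-D$ is ample, and the union of the supports of $\Gamma,D,R$ is snc. We still have $\phi_*(\Gamma+D)\ge0$, and $\Gamma+D$ has a coefficient $\ge1$.

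*Step 2.* We reach the setting of 3.1. Let $s\in(0,1]$ be the least number for which
$$\Theta=s(\Gamma+D)-(1-s)R$$
has a coefficient equal to $1$. Then
$$2H-(K_Y+\Theta)\sim_{\mathbb Q}s(H-K_Y-\Gamma)+s(H-D)+(1-s)(d+3)H$$
is ample. The divisor $F=\lceil(\Gamma+D)^-\rceil$ is exceptional over $X$, and $\lceil\Theta^-\rceil\le R+F$. Also
$$K_Y\preceq H-\Gamma\le H+D+F\preceq2H+F.$$
Therefore $2H+\lceil\Theta^-\rceil\preceq(d+5)M+2F$, and the right hand side has volume at most $(d+5)^dr$.

*Step 3.* We derive a contradiction. Proposition 3.3, applied to $2H$ and $\Theta$, gives $S$ with $a(S,Y,\Theta)<\epsilon/2$. Since $\delta'H-D$ is ample, it also gives $\operatorname{ord}_SD\le\delta'c/2\le\epsilon/2$. But then
$$a(S,Y,\Theta)=s\,a(S,Y,\Gamma+D)+(1-s)\,a(S,Y,-R)\ge s\frac\epsilon2+(1-s)\ge\frac\epsilon2.$$
∎

## 4. Birational anti-pluricanonical systems of bounded volume

In this section we find a multiple of $-K_X$ which defines a birational map and has bounded volume. The multiple itself will be bounded in Section 5.

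**4.1. Base loci at a very general point.** Let $X$ be a normal projective variety of dimension $d$, and let $M$ be an ample divisor. For a smooth point $x$ and a rational $t>0$, put
$$B_t(x)=\bigcap\{\operatorname{Supp}D\mid0\le D\sim_{\mathbb Q}M,\ \operatorname{mult}_xD\ge t\}.$$
If there is no such $D$, this is $X$. These sets contain $x$ and increase with $t$. For sufficiently divisible $k$, $B_t(x)$ is the base locus of $V_{k,kt}(x)$, where $V_{k,j}(x)=H^0(\mathcal O_X(kM)\otimes\mathfrak m_x^j)$.

**Lemma 4.2.** *Let $x$ be very general, let $0<b<t$ be rational, and let $G\ne X$ be an irreducible component of $B_b(x)$ through $x$, of dimension $f$.*

1. *If $0\le D\sim_{\mathbb Q}M$ and $\operatorname{mult}_xD\ge t$, then $\operatorname{mult}_GD\ge t-b$.*
2. *If $G$ is also a component of $B_{b+1}(x)$, then $M^f\cdot G\le(b+1)^d$.*

*Proof.* (1) This is the argument of [EKL, Proposition 2.3]. Take $k$ sufficiently divisible. As $x$ is very general, the spaces $V_{k,kb}(y)$ and $V_{k,kt}(y)$ form vector bundles over a neighbourhood $U$ of $x$. The base loci of the $V_{k,kb}(y)$ form a closed subset of $X\times U$. Let $\mathcal G$ be a component of it containing $G\times\{x\}$. Since $x$ is very general and $(x,x)\in\mathcal G$, this component contains the diagonal. So it dominates the first factor $X$.

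Extend the equation of $kD$ to a family $s_y\in V_{k,kt}(y)$, shrinking $U$ if necessary. View $s$ as a section on $X\times U$, and let $\mu$ be its multiplicity along $\mathcal G$. At a general point of $\mathcal G$ the directions of $U$ span the normal space, because $\mathcal G$ dominates $X$. Hence some derivative of $s$ of order $\mu$ in the variable $y$ does not vanish on $\mathcal G$.

Derivatives in $y$ of order at most $k(t-b)$ belong to $V_{k,kb}(y)$, so they do vanish on $\mathcal G$. Thus $\mu>k(t-b)$. Restricting to $y=x$ gives (1).

(2) Put $e=d-f$. For sufficiently divisible $k$, let $kP_k$ be the moving part of $V_{k,k(b+1)}(x)$ on a resolution of its base ideal. Counting the conditions imposed at $x$ and applying Fujita approximation [L, Theorem 11.4.11], we get
$$\limsup_k P_k^d\ge M^d-(b+1)^d.$$

Choose $l$ with $lM$ very ample, and let $T$ be the intersection of $f$ general members of $|lM|$. It meets $G$ in $l^fM^f\cdot G$ points. These are smooth points of $T$ and isolated points of $T\cap B_{b+1}(x)$. Blow them up on $T$, with exceptional divisors $E_i$.

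No curve of $T$ through one of these points lies in $B_{b+1}(x)$. So (1), with $t=b+1$, shows that $M|_T-\sum E_i$ is nef. It also shows that $P_k|_T\preceq M|_T-\sum E_i$ on a common model. Comparing top self-intersections and dividing by $l^f$ gives the second inequality in
$$P_k^d\le P_k^e\cdot M^f\le M^d-M^f\cdot G.$$
The first holds because $P_k\preceq M$ and both are nef. Letting $k$ grow proves (2). ∎

Call a subvariety $G$ of dimension $f$, with $0<f<d$, *$(r,t)$-special* if it meets the smooth locus of $X$ and

- $M^f\cdot G\le r$, and
- for some $k$ with $kM$ Cartier, $G$ is a component of the base locus of the system $\mathfrak d_G\subset|kM|$ of divisors with multiplicity $\ge kt$ along $G$.

**Proposition 4.3.** *Assume Theorem 1.3 in dimensions less than $d$. Given $r\in\mathbb N$ and $\epsilon>0$, there is $t\in\mathbb N$, depending only on $d,r,\epsilon$, with the following property. Assume*

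- *$X$ is an $\epsilon$-lc Fano variety of dimension $d$, and*
- *$M=-mK_X$ with $m\in\mathbb N$, and $|M|$ defines a birational map.*

*Then no $(r,t)$-special subvariety passes through a very general point of $X$.*

*Proof.* By assumption there is $v_0>0$ such that every $\epsilon$-lc Fano variety of positive dimension less than $d$ has anticanonical volume at least $v_0$. Choose a rational $\delta>0$ for which Theorem 1.2 holds with $r,\epsilon$ in all dimensions less than $d$, and such that $\delta r<v_0$. Take $t>\max\{r,3d/\delta\}$, and suppose that the conclusion fails.

*Step 1.* We construct a rational fibration. For fixed $k$, being special is a constructible condition on each component of the Hilbert scheme. By countability, some smooth locally closed subvariety $Z^\circ$ of the Hilbert scheme parametrises special subvarieties $G_z$, with a common $k$, whose universal family $\mathcal U$ dominates $X$. Put $f=\dim G_z$ and $\mathfrak d_z=\mathfrak d_{G_z}$.

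We claim that $\mathcal U\to X$ is birational. For $(x,z)$ in a dense open subset of $\mathcal U$, the system $|M|$ is free and defines an embedding near the smooth point $x$, and $G_z$ is the only component of the base locus of $\mathfrak d_z$ through $x$.

Suppose that also $x\in G_{z'}$, and that some $D\in\mathfrak d_z$ does not contain $G_{z'}$. Cut $D\cap G_{z'}$ by $f-1$ general members of $|M|$ through $x$. Then $x$ is an isolated point of the intersection, of multiplicity at least $kt$. As $M$ is ample, this gives $kt\le kM^f\cdot G_{z'}\le kr$, a contradiction. So $G_{z'}$ lies in the base locus of $\mathfrak d_z$, and therefore $z'=z$. The claim follows.

Choose a smooth projective compactification $Z$ of $Z^\circ$, and a log resolution $\phi\colon W\to X$ which resolves both $|M|$ and $X\dashrightarrow Z$. Write $K_W+\Gamma=\phi^*K_X$, and let $H$ be the moving part of $|M|$ on $W$. After shrinking $Z^\circ$, the morphism $W\to Z$ is smooth over $Z^\circ$, and its fibre $F$ over each $z\in Z^\circ$ satisfies the following:

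- $F$ is irreducible, $\phi(F)=G_z$, and $\phi$ is an isomorphism at the generic point of $F$;
- $(F,\Gamma_F)$ is sub-$\epsilon$-lc and $-(K_F+\Gamma_F)$ is nef, where $\Gamma_F=\Gamma|_F$;
- $H|_F$ is big and $H|_F\preceq M_F:=\phi^*M|_F$.

*Step 2.* We show that the $G_z$ are isolated centres of small divisors. Let $0\le\Delta\sim_{\mathbb Q}aM$ with $a\le2\delta/3$. Assume that $G=G_z$ is an irreducible component of $\operatorname{Nklt}(X,\Delta)$, and that $(X,\Delta)$ is lc at its generic point. We claim that $G$ is a connected component of $\operatorname{Nklt}(X,\Delta)$.

The pair $(W,\phi^*\Delta)$ and the subvariety $F$ also satisfy the assumptions of 2.3, with the same lc places. The two log canonical divisors differ by $\Gamma$, whose support does not contain $F$. So the definition in 2.3 gives
$$\alpha_{X,\Delta}(P)=\alpha_{W,\phi^*\Delta}(P)-\operatorname{ord}_P\Gamma_F$$
for every prime divisor $P$ over $F$.

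Apply Theorem 2.4 to $(W,\phi^*\Delta)$. Since $K_W|_F\sim K_F$, on some resolution $\rho\colon F'\to F$ we have
$$K_{F'}+B'+J\equiv\rho^*(K_F+aM_F),$$
with $J$ nef and $\rho_*B'\ge0$. The divisor $J+\frac\delta3\rho^*M_F$ is big, so it is $\mathbb Q$-linearly equivalent to some $J'\ge0$. Put $D=\rho_*(B'+J')$. Then $D\ge0$ and $D\equiv(a+\frac\delta3)M_F\preceq\delta M_F$.

By the negativity lemma, $K_{F'}+B'+J'=\rho^*(K_F+D)$. Hence $a(P,F,D)\le\alpha_{W,\phi^*\Delta}(P)$, and therefore
$$a(P,F,\Gamma_F+D)\le\alpha_{X,\Delta}(P)\quad\text{for every }P.\tag{4.3.1}$$

If $P$ is a divisor on the normalisation $G^\nu$ of $G$, then $\alpha_{X,\Delta}(P)\le1$ by Theorem 2.4(2). So (4.3.1) shows that the pushdown of $\Gamma_F+D$ to $G^\nu$ is effective. Theorem 1.2 now applies to $F\to G^\nu$, and shows that $(F,\Gamma_F+D)$ is sub-klt. By (4.3.1) again, $\alpha_{X,\Delta}(P)>0$ for all $P$. The claim follows from Theorem 2.4(3).

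*Step 3.* We show that the $G_z$ are pairwise disjoint and that $\delta m\ge1$. Let $0\le\Delta_0\sim_{\mathbb Q}a_0M$ with $0\le a_0\le\delta/3$, and assume that $(X,\Delta_0)$ is klt at the generic point of $G_z$. Let $\lambda$ be the lc threshold there of $\mathfrak d_z$ with respect to $(X,\Delta_0)$. Blowing up $G_z$ shows that $\lambda k\le d/t\le\delta/3$.

Add to $\Delta_0$ the average of sufficiently many general members of $\mathfrak d_z$, multiplied by $\lambda$, and call the result $\Delta(z,\Delta_0)$. Near the generic point of $G_z$, the system $\mathfrak d_z$ has no base points outside $G_z$. So by Bertini's theorem $\Delta(z,\Delta_0)$ satisfies the assumptions of Step 2.

Now let $z\ne z'$ be any two points of $Z^\circ$, and put $\Delta_1=\Delta(z,0)$. If $G_{z'}\subset\operatorname{Nklt}(X,\Delta_1)$, let $\Delta=\Delta_1$. Otherwise let $\Delta=\Delta(z',\Delta_1)$. In either case $\operatorname{Nklt}(X,\Delta)$ contains both $G_z$ and $G_{z'}$, and by Step 2 one of them is a connected component of it. Neither contains the other, so they are disjoint and $\operatorname{Nklt}(X,\Delta)$ is disconnected.

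By the connectedness theorem, $-(K_X+\Delta)$ is not ample. Since $\Delta\sim_{\mathbb Q}-amK_X$ with $a\le\delta$, we get $\delta m\ge1$.

*Step 4.* We finish using induction. By Step 3 the birational morphism $\mathcal U\to X$ is injective, so it is an open immersion by Zariski's main theorem. A general fibre $G$ of $\mathcal U\to Z^\circ$ is therefore an $\epsilon$-lc Fano variety with $K_G\sim_{\mathbb Q}K_X|_G$. Hence
$$mv_0\le m^f(-K_G)^f=M^f\cdot G\le r.$$
This gives $\delta m\le\delta r/v_0<1$, contradicting Step 3. ∎

**Proposition 4.4.** *Assume Theorem 1.3 in dimensions less than $d$, and let $\epsilon>0$. There is $r\in\mathbb N$, depending only on $d$ and $\epsilon$, such that every $\epsilon$-lc Fano variety $X$ of dimension $d$ admits $m\in\mathbb N$ for which*

- *$|-iK_X|$ defines a birational map for every $i\ge m$, and*
- *$(-mK_X)^d\le r$.*

*Proof. Step 1.* We choose $m$. Put $L=-K_X$, and let $\sigma>0$ be its Seshadri constant at a very general point. Let $m$ be the least natural number with $m\sigma>2d$.

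Let $i\ge m$, and let $x\ne y$ be very general points. On the blowup of these points, $iL-d(E_x+E_y)$ is nef and big. Vanishing on a resolution shows that $|K_X+iL|=|(i-1)L|$ separates $x$ and $y$, so this system defines a birational map. This proves the first assertion. It also shows that $m\ge2$, whence $m\sigma\le2(m-1)\sigma\le4d$.

*Step 2.* We bound the volume of $M=mL$. We find natural numbers $b_1,\dots,b_d$, depending only on $d$ and $\epsilon$, such that $\dim_xB_{b_f}(x)\ge f$ for very general $x$.

If $x$ is an isolated point of $B_t(x)$, then $M\cdot C\ge t\operatorname{mult}_xC$ for every curve $C$ through $x$, so $t\le m\sigma$. We can thus take $b_1=4d+1$.

Suppose that $b_f$ has been found, with $f<d$. Let $t$ be given by Proposition 4.3 for the degree bound $(b_f+1)^d$, and put $b_{f+1}=b_f+t$. Assume that $\dim_xB_{b_{f+1}}(x)\le f$. Then $B_{b_f}(x)$ has a component $G$ through $x$ of dimension $f$, and $G$ is also a component of $B_{b_f+1}(x)$ and of $B_{b_f+t}(x)$. By Lemma 4.2 it is $((b_f+1)^d,t)$-special, contrary to Proposition 4.3.

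In the end $B_{b_d}(x)=X$. So no effective divisor $\mathbb Q$-linearly equivalent to $M$ has multiplicity $\ge b_d$ at $x$. Counting conditions gives $M^d\le r:=b_d^{\,d}$. ∎

## 5. Proof of the main results

We first show that one divisor of bounded degree controls the base loci of all high anti-pluricanonical systems.

**Lemma 5.1.** *Given $d,r\in\mathbb N$, there is $c\in\mathbb N$ with the following property. Assume*

- *$X$ is a Fano variety of dimension $d$, and $M=-mK_X$ with $m\in\mathbb N$,*
- *$|M|$ defines a birational map, and $M^d\le r$.*

*Then there is $P\in|K_X+cM|$ such that, for every $j\ge cm$ and every prime divisor $E$ over $X$, some $D\in|-jK_X|$ satisfies $\operatorname{ord}_ED\le\operatorname{ord}_EP$.*

*Proof. Step 1.* We define $P$. The image of $X$ under $|M|$ has degree at most $r$, so it lies in a bounded family. Resolving in families, we find a resolution $V$ of the image, a very ample divisor $A$ on $V$, and $c_0\in\mathbb N$ depending only on $d,r$, such that $|c_0H-A|\ne\emptyset$. Here $H$ is the pullback of the hyperplane class. Put $c=(d+1)c_0$.

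Let $\phi\colon Y\to X$ and $\psi\colon Y\to V$ be a sufficiently high common resolution, and choose canonical divisors compatibly. Changing $A$ in its linear equivalence class, we may assume that $\psi^*A\le c_0\phi^*M$. Put
$$A'=K_V+(d+1)A,\qquad R=\phi^*(K_X+cM)-\psi^*A'.$$
Since $K_Y\ge\psi^*K_V$, we have $\phi_*R\ge0$. The divisor $A'$ is free. Choose $0\ne h_0\in H^0(A')$ and put $P=\operatorname{div}h_0+K_X+cM$. Then $\phi^*P\ge R$, so $P\ge0$. The divisor $P$ does not depend on $Y$.

*Step 2.* We find $D$. We may assume that $E$ is a divisor on $Y$, and that the divisors below have snc support. Put
$$N=-(j-cm+1)\phi^*K_X,\qquad N_V=\lceil\psi_*N\rceil,\qquad\Xi=\psi^*N_V-N.$$
Then $N$ is semi-ample and big, and $\Xi\ge0$ by the negativity lemma. For sufficiently divisible $l$ there is an ideal $\mathfrak a\subset\mathcal O_V$ with $\mathfrak a\mathcal O_Y=\mathcal O_Y(-l\Xi)$.

Let $\mathcal J$ be the multiplier ideal $\mathcal J(\mathfrak a^{1/l})$. By subadditivity [L, Theorem 9.5.20], $\mathfrak a\subset\mathcal J(\mathfrak a)\subset\mathcal J^l$. Hence $\operatorname{ord}_E\mathcal J\le\operatorname{ord}_E\Xi$. The sheaf
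$$\mathcal O_V(A'+N_V)\otimes\mathcal J=\psi_*\mathcal O_Y\big(K_Y+\lceil N\rceil+(d+1)\psi^*A\big)$$
is globally generated, by vanishing and Castelnuovo–Mumford regularity. So a general section $h$ of it satisfies
$$\operatorname{ord}_E(\operatorname{div}h+\psi^*A'+N)=\operatorname{ord}_E\mathcal J-\operatorname{ord}_E\Xi\le0.$$

Put $D=\operatorname{div}h-jK_X$. The second description of the sheaf shows that $D\ge0$, because $(d+1)\psi^*A\le c\phi^*M$. Finally $\phi^*D=\operatorname{div}h+\psi^*A'+N+R$, so
$$\operatorname{ord}_ED\le\operatorname{ord}_ER\le\operatorname{ord}_EP.$$
∎

*Proof of Theorem 1.3.* The case $d=1$ is clear, and we use induction on $d$. Take $r$ and $M=-mK_X$ from Proposition 4.4, then $c$ and $P$ from Lemma 5.1, and $\delta$ from Theorem 1.2. Put $q=\lceil c/\delta\rceil$. The numbers $r,c,q$ depend only on $d$ and $\epsilon$.

Let $\phi\colon Y\to X$ be a resolution of $X$ and of $|M|$, with moving part $H$, and write $K_Y+\Gamma=\phi^*K_X$. Since $\frac1qP\preceq\delta M$, Theorem 1.2 applied to $\frac1q\phi^*P$ shows that $(X,\frac1qP)$ is klt.

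Put $j=(c+2q+2)m$, and let $D\in|-jK_X|$ be general. By Lemma 5.1, the fixed part of $|-jK_X|$ on any log resolution is at most the pullback of $P$. So $(X,\frac1qD)$ is lc by Bertini's theorem. With $\Delta=\frac1{2q}D$, we find that

- $(X,\Delta)$ is $\frac\epsilon2$-lc, and $K_X+\Delta$ is ample,
- $\operatorname{vol}(2q(K_X+\Delta))\le(c+2q+2)^dr$, and
- $K_X+2q(K_X+\Delta)\sim-(j-2q-1)K_X$ defines a birational map, since $j-2q-1\ge m$.

By Theorem 2.6 there is a very ample divisor $A$ on $X$ such that
$$A^{d-1}\cdot D=j\,A^{d-1}\cdot(-K_X)$$
is bounded in terms of $d$ and $\epsilon$. As $A^{d-1}\cdot(-K_X)$ is a positive integer, $j$ is bounded. The pair $(X,\frac1jD)$ is klt because $j>2q$, and $|-jK_X|$ defines a birational map because $j\ge m$. ∎

*Proof of Theorem 1.1.* Assume first that the ground field is $\mathbb C$. Since $-(K_X+B)$ is nef and big, there is an $\mathbb R$-boundary $\Delta\ge B$ such that $K_X+\Delta\sim_{\mathbb R}0$ and $(X,\Delta)$ is $\frac\epsilon2$-lc.

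By [BCHM], $X$ has a small $\mathbb Q$-factorialisation $X'$, and $X'$ is a Mori dream space. Run an MMP on the big divisor $-K_{X'}$, and let $X''$ be the ample model of the outcome. The pushdown of $\Delta$ makes $X''$ a pair crepant to $(X,\Delta)$. So $X''$ is an $\frac\epsilon2$-lc Fano variety. Theorem 1.3 gives a bounded $j$ and a klt pair $(X'',\Omega'')$ with $j(K_{X''}+\Omega'')\sim0$.

On a common resolution, the pullback of $-K_{X'}$ is the pullback of $-K_{X''}$ plus an effective divisor. Hence the crepant transform of $\Omega''$ on $X'$ is effective. Its pushdown $\Omega$ gives a klt pair $(X,\Omega)$ with $j(K_X+\Omega)\sim0$. Moreover $\Omega\sim_{\mathbb Q}-K_X$ is big. By Theorem 2.7, the varieties $X$ form a bounded family.

Over a general ground field, $(X,B)$ is defined over a countable algebraically closed subfield $k_0$, which we embed in $\mathbb C$. The resulting complex variety has a very ample divisor of degree bounded in terms of $d$ and $\epsilon$. Spreading this divisor out over a $k_0$-variety and specialising at a general closed point gives such a divisor over $k_0$, and hence on $X$. Varieties of bounded dimension and degree form a bounded family. ∎
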